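# Metastability in infinite volume: the sharp relaxation rate and the scaling limit of the stochastic Allen–Cahn equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the stochastic Allen–Cahn equation on the whole line at temperature $\varepsilon\to0$. We prove that its spectral gap is $(1+o(1))\frac{48}{\pi}e^{-4\sqrt2/(3\varepsilon)}$. We also prove that, on the exponentially large scales set by the gap and the correlation length, the solution converges to the continuum noisy voter model of the marked Brownian web. This derives the predicted diffusion, annihilation and nucleation of kinks from the equation.

## 1. Introduction

Berglund, Fernandez and Gentz [1] studied how a long chain of coupled bistable diffusions switches between its two synchronised states. Their large-$N$ limit is
$$\partial_tu=\partial_x^2u+u-u^3+\sqrt{2\varepsilon}\,\dot W \tag{1}$$
on a circle of fixed length, where $\dot W$ is space-time white noise. There the system switches through a single critical droplet. In an extended system many droplets compete, and no single saddle governs the dynamics. We treat this case by taking $x\in\mathbb R$.

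### Previous results

* **Fixed volume.** The Arrhenius exponent is due to Faris and Jona-Lasinio [2]. Eyring–Kramers prefactors were proved for transition times in [3, 4], and for the spectral gap by Brooks and Di Gesù [5]. Their 2026 paper explicitly leaves aside the case of diverging length.
* **Kink motion.** A single kink diffuses [6, 7, 8]. Several kinks and their annihilation were studied in [9]. These results concern scales polynomial in $1/\varepsilon$, on which nothing nucleates.
* **Equilibrium.** Following [10, 11], Bertini, Buttà and Di Gesù [12] proved that kinks are asymptotically Poisson under the Gibbs measure. They describe this as a preliminary step towards the dynamics in diverging volume.

The large-scale dynamics was predicted to consist of diffusion, annihilation and pair nucleation of kinks [13, 14]. The candidate limit was constructed by Fontes, Isopi, Newman and Ravishankar [15]; see also the introduction of [10]. To our knowledge, neither the convergence nor the relaxation rate had been proved.

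### Results

Let $U(a)=\frac14(1-a^2)^2$ and $H(\phi)=\int\frac12\phi'^2+U(\phi)$. The kink $q(x)=\tanh(x/\sqrt2)$ has energy $E_0=\|q'\|_2^2=2\sqrt2/3$.

Let $e_0<e_1<\cdots$ and $\psi_0,\psi_1,\dots$ be the eigenvalues and normalised eigenfunctions of $\mathsf H=-\frac\varepsilon2\partial_a^2+U/\varepsilon$. The Gibbs measure $\mu$, formally $e^{-H/\varepsilon}$, is the law of the stationary diffusion $x\mapsto\phi(x)$ with generator $\mathsf L=-\psi_0^{-1}(\mathsf H-e_0)\psi_0$.

Equation (1) on $\mathbb R$ is well posed and reversible for $\mu$. Its Dirichlet form is the closure of
$$\mathcal E(F)=\varepsilon\,\mu\big(\|\nabla F\|_{L^2(\mathbb R)}^2\big)$$
on cylinder functions, that is, $C_b^\infty$ functions of finitely many $\langle\phi,h_i\rangle$ with $h_i\in C_c^\infty$ [16, 17].

The inverse correlation length is $m=e_1-e_0$. The classical tunnelling formula ([18]; see [12, Prop. 3.1]) reads
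$$m^2=(1+o(1))\frac{48E_0}{\pi\varepsilon}e^{-2E_0/\varepsilon}.$$
Put $\lambda=\varepsilon m^2/E_0$.

**Theorem 1.** *As $\varepsilon\to0$, the spectral gap of (1) on $\mathbb R$ satisfies*
$$\inf_F\frac{\mathcal E(F)}{\operatorname{Var}_\mu F}=(1+o(1))\lambda=(1+o(1))\,\frac{48}{\pi}\exp\Big(-\frac{4\sqrt2}{3\varepsilon}\Big).$$

The two-colour continuum noisy voter model [15] with initial condition $\Sigma_0$ is the $\pm1$-valued field $\Sigma$ with moments
$$E\prod_i\Sigma(t_i,x_i)=E\Big[e^{-\int_0^\infty N_r\,dr}\prod_{y\in\mathcal Y}\Sigma_0(y)\Big].\tag{2}$$
Here independent Brownian motions with generator $\partial_x^2$ run backwards in time from the points $(t_i,x_i)$ and annihilate in pairs on meeting. The number alive at time $r$ is $N_r$, and $\mathcal Y$ is the set of positions at time $0$. This model is the continuum description of domain walls that diffuse, annihilate and nucleate in pairs.

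**Theorem 2.** *Let $u(0,\cdot)$ have a density with respect to $\mu$ that is bounded uniformly in $\varepsilon$. Suppose that $u(0,x/m)\to\Sigma_0(x)$ in finite-dimensional distributions. Then*
$$u(t/\lambda,\,x/m)\to\Sigma(t,x)$$
*in finite-dimensional distributions on $[0,\infty)\times\mathbb R$. This applies to the stationary solution, for which $\Sigma_0$ changes sign at a Poisson process of intensity $\frac12$.*

For example, (2) gives $\operatorname{erfc}\sqrt t$ as the limiting equilibrium autocorrelation at a point. We do not treat arbitrary deterministic initial data or circles of growing length.

### Method

We couple $\mu$ to a hidden spin chain that is *exactly* an Ising chain, and compare $\mathcal E$ with the Glauber form of that chain. Moves of isolated walls are compared with the sharp constant (§5). All other moves, including nucleation, are compared only up to a factor $e^{o(1/\varepsilon)}$ (§§3–4). A decimation removes this loss (§6), which expresses the fact that nucleation is limited by diffusion. The nucleation saddle is never analysed.

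We borrow several general ideas: two-scale decompositions (Grunewald–Otto–Villani–Westdickenberg), intrinsic ultracontractivity (Davies–Simon), canonical paths (Jerrum–Sinclair), coupling by change of measure (Arnaudon–Thalmaier–Wang), splitting of Markov kernels (Nummelin), and constrained Poincaré inequalities (Martinelli–Toninelli).

**Conventions.** Throughout, $\varepsilon$ is small. The letter $K$ denotes any factor $e^{o(1/\varepsilon)}$. A quantity is *negligible* if it is $O(e^{-c/\varepsilon})$ for some $c>0$. Let $b$ be the power of two in $[\varepsilon^{-2},2\varepsilon^{-2})$. We write $\|\cdot\|_B$ for the $L^2(B)$ norm, $\phi_B$ for the restriction of $\phi$ to $B$, and $\mu_B^{a,y}$ for the law of $\phi_B$ given its endpoint values $a,y$.

## 2. Static estimates

Let $\nu=\psi_0^2\,da$ and $g=\psi_1/\psi_0$, which is odd and which we take positive on $(0,\infty)$. Put $\gamma=\sup|g|$. The transition density of $\mathsf L$ with respect to $\nu$ is
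$$p_t(a,y)=1+e^{-mt}g(a)g(y)+r_t(a,y),$$
where the kernel $r_t$ annihilates $1$ and $g$. Let $S(a)=\min_\pm|\int_{\pm1}^a\sqrt{2U}|$, so that $S(0)=E_0/2$.

We use the following standard facts ([18]; see [12, Prop. 3.1]):

* $e_0\to1/\sqrt2$ and $e_2-e_0\to\sqrt2$;
* $\varepsilon\log\psi_0\to-S$ locally uniformly;
* $\psi_0(a)\le e^{-c|a|/\varepsilon}$ for large $|a|$.

By the Feynman–Kac formula and the theorems of Schilder and Varadhan, $\mu$ satisfies a large deviation principle in $C([-R,R])$ with good rate function
$$S(\phi(-R))+H_{[-R,R]}(\phi)+S(\phi(R)).\tag{3}$$
Likewise, for fixed $t$, $\varepsilon\log p_t(a,y)\to S(a)+S(y)-\mathsf A_t(a,y)$ locally uniformly. Here $\mathsf A_t(a,y)$ is the least energy of a path of length $t$ from $a$ to $y$.

Let $G_\pm$ be symmetric intervals around $\pm1$ that shrink to points so slowly that $G=G_+\cup G_-$ satisfies $\nu(G^c)\le\varepsilon^3$. Put $J(y)=|\int_1^y\sqrt{2U}|-S(y)$. Thus $J=E_0$ on $(-\infty,-1]$, $J=E_0-2S$ on $[-1,0]$, and $J=0$ on $[0,\infty)$.

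**Lemma 3.**

(a) *We have $p_t\le e^{C/\varepsilon}$ for $t\ge1$, and $|r_t|\le e^{-t}$ for $t\ge\varepsilon^{-3/2}$. Also $1\le\gamma^2\le1+2m\varepsilon^{-3/2}$.*

(b) *Uniformly on $\mathbb R$, $\Gamma:=\gamma+g+m=e^{-(J+o(1))/\varepsilon}$. In particular, $g-\operatorname{sgn}$ is negligible on $\{|a|\ge\frac12\}$.*

(c) *Given $\eta>0$, for every large fixed $\ell$ we have $|\varepsilon\log p_t(a,y)+J(y)|\le\eta$ for all $a\in G_+$, $y\in\mathbb R$ and $\ell\le t\le10b$.*

(d) *For each small $\delta$ there is $\delta_1\in(0,\delta)$ such that the diffusion started within $\delta_1$ of $1$ has negligible probability of leaving $(1-\delta,1+\delta)$ before time $11b$.*

*Proof.* (a) The function $\beta=\varepsilon\psi_0'/\psi_0$ solves $\varepsilon\beta'=2U-2\varepsilon e_0-\beta^2$ without blowing up, so $|\beta(a)|\le C(1+a^2)$. Hence $\varepsilon\log\psi_0\ge-C(1+|a|^3)$.

For $0\le\alpha\le1$, direct calculation gives $\mathsf H\psi_0^\alpha\ge(1-\alpha)\varepsilon^{-1}U\psi_0^\alpha$. So for large $C$ the function $e^{Ct/\varepsilon}\psi_0^{1-(1-3t)^4}$ is a supersolution of $\partial_t+\mathsf H$ on $[0,\frac13]$. Therefore $e^{-\mathsf H/3}1\le e^{C/\varepsilon}\psi_0$.

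Write $e^{-\mathsf H}$ as a product of three equal factors and bound the middle kernel by $C\varepsilon^{-1/2}$. This gives $p_1\le e^{C/\varepsilon}$, and hence the same bound for $t\ge1$. The spectral expansion gives $|r_t|\le e^{-(t-1)(e_2-e_0)}\sup p_1$. Finally, $p_t(a,-a)\ge0$ at $t=\varepsilon^{-3/2}$ gives the upper bound on $\gamma$.

(b) Integrating $\mathsf Lg=-mg$ gives
$$g'(y)=\frac{2m}{\varepsilon\psi_0(y)^2}\int_{|y|}^\infty g\,d\nu>0.$$
Since $1/\gamma\le\nu(|g|)\le1$, the integral is at most $1$, and it tends to $\frac12$ when $|y|<1$. Thus $g'\le Ke^{-J/\varepsilon}$ on $[-1,0]$, with a matching lower bound on compact subsets of $(-1,0]$. Moreover
$$\gamma+g(-1)=\gamma-g(1)\le\frac{\nu(\gamma-|g|)}{\nu([0,1])}\le Km.$$
Now integrate $g'$ on $[-1,0]$, and use monotonicity elsewhere.

(c) We may assume $\eta$ small. Fix $R$ with $(\sup p_1)^2\nu(|y|>R)\le m^2$. As $t\to\infty$, $\mathsf A_t(1,\cdot)\to J+S$ locally uniformly. So for large $\ell$ the ratio $p_{\ell-1}(a,\cdot)/\Gamma$ lies between $e^{-\eta/2\varepsilon}$ and $e^{\eta/2\varepsilon}$ on $[-R,R]$.

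Apply $e^{s\mathsf L}$ with $s=t-\ell+1\ge1$. The region $|y|>R$ contributes $O(m^2)$, and $e^{s\mathsf L}\Gamma=\gamma+e^{-ms}g+m$ lies between $\Gamma/2$ and $Cb\Gamma$. Conclude by (b).

(d) We have $\mathsf L\psi_0^{-1}=(e_0-U/\varepsilon)\psi_0^{-1}\le K$. By optional stopping, the probability is at most $K\exp\{(S(a)-\min_\pm S(1\pm\delta))/\varepsilon\}$, where $a$ is the starting point. ∎

## 3. One good boundary value removes metastability

**Proposition 4.** *Let $B$ be an interval of length $b,2b,\dots$, or $10b$. Uniformly in $a\in G$, $y\in\mathbb R$ and cylinder functions $F$,*
$$\operatorname{Var}_{\mu_B^{a,y}}F\le K\,\mu_B^{a,y}\big(\|\nabla F\|_B^2\big).$$

*Proof.* By symmetry, assume $a\in G_+$.

**Step 1: the same inequality on $[0,L]$, with $L$ fixed.** Equation (1) with boundary values $a,y$ is reversible for $\mu_{[0,L]}^{a,y}$, with the gradient Dirichlet form [19]. We compare it with the deterministic flow with boundary values $1,y$. All bounds will be uniform in $y$ and in the initial data.

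A stationary solution with $\phi(0)=1$ and $\phi'(0)=s$ satisfies $\phi'^2=s^2+2U(\phi)$, so it is monotone. For $y\ne1$, the condition $\phi(L-)=y$ determines $s$ through $L=|\int_1^y(s^2+2U)^{-1/2}|$. Hence each $y\in[-\infty,\infty]$ has exactly one stationary solution $\phi^y$. It depends continuously on $y$, locally uniformly on $[0,L)$. For finite $y$ it minimises $H$.

It follows that if $\phi_n$ has boundary values $1,y_n$, then
$$\|\phi_n-\phi^{y_n}\|_\infty\le C,\quad\|\phi_n''-U'(\phi_n)\|_2\to0\quad\Longrightarrow\quad\|\phi_n-\phi^{y_n}\|_2\to0.\tag{4}$$
Indeed, we may assume $y_n\to y\in[-\infty,\infty]$. Then $\phi_n$ is bounded in $H^2_{\rm loc}([0,L))$, and in $H^2([0,L])$ if $y$ is finite. Every limit point is stationary with boundary values $1,y$, so it equals $\phi^y$. Dominated convergence gives (4).

The difference $h$ of two deterministic solutions satisfies $\partial_th=h''+(1-\mathsf c)h$ with $\mathsf c\ge h^2/4$. Hence $|h|\le C$ for $t\ge1$. Since $U''\ge-1$, every deterministic solution satisfies
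$$\tfrac12\tfrac d{dt}\|u-\phi^y\|_2^2\le H(\phi^y)-H(u)+\tfrac12\|u-\phi^y\|_2^2.$$
Integration over $[1,2]$ gives $H(u_2)-H(\phi^y)\le C$, and so $\int_2^\infty\|\partial_tu\|_2^2\,dt\le C$. By (4), for each $\eta>0$ there is $t_0$ such that any two deterministic solutions are $\eta$-close in $L^2$ at some time $t\le t_0$.

Let $Z$ be the stochastic convolution with zero boundary values. Take a stochastic and a deterministic solution whose initial data differ by a linear function. Their difference has the form $\hat h+Z$, where $\partial_t\hat h=\hat h''+(1-\mathsf c)(\hat h+Z)$ and $\mathsf c\ge0$. By the maximum principle, it is at most $Ce^{t}(\sup|Z|+|a-1|)$. This tends to $0$ in probability on $[0,t_0]$. So with probability at least $\frac12$, two stochastic solutions are $2\eta$-close in $L^2$ at time $t$.

On the next unit of time, parametrised by $s\in[0,1)$, use the same noise for both and add to the second the drift $h_s/(1-s)$, where $h_s$ is their current difference. Then $\|h_s\|_2\le2e\eta(1-s)$, so they meet at $s=1$. By Girsanov's theorem, this change costs relative entropy at most $C\eta^2/\varepsilon$, with $C$ absolute.

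By the inequality $1-d_{TV}\ge\frac12e^{-\rm entropy}$, any two laws at time $t_0+1$ therefore overlap by at least $\frac14e^{-C\eta^2/\varepsilon}$. For a reversible process, the gap is at least this overlap divided by $t_0+1$. Since $\eta$ is arbitrary, Step 1 follows.

**Step 2: sweeping.** Take $\eta$ and a power of two $\ell$ as in Lemma 3(c), and write $B=[0,n\ell]$. Under $\mu$, the event that $\phi(\ell),\dots,\phi((n-1)\ell)$ all lie in $G_+$ has probability at least $\frac13$. This follows from Lemma 3(d) and $\nu(G^c)\le\varepsilon^3$.

Sample $Y_1,\dots,Y_{n-1}$ from $\mu$ conditioned on this event, put $Y_0=a$, and join these values by bridges to form $\phi^*$. Independently, sample $\phi\sim\mu_B^{a,y}$. For $0\le j<n$, let $\phi^{(j)}$ equal $\phi^*$ on $[0,j\ell]$ and $\phi$ on $[(j+1)\ell,n\ell]$, with a fresh bridge in between.

Then $\phi^{(0)}\sim\mu_B^{a,y}$, and $\phi^{(n-1)}$ is independent of it. With $y'=\phi((j+1)\ell)$, the law of $\phi^{(j)}$ for $j\ge1$ has density with respect to $\mu_B^{a,y}$ at most
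$$\frac{3\,p_{(j+1)\ell}(a,y')}{p_\ell(a,Y_1)\,p_\ell(Y_j,y')}\le3e^{3\eta/\varepsilon}.$$

The paths $\phi^{(j-1)}$ and $\phi^{(j)}$ agree outside $((j-1)\ell,(j+1)\ell)$, and take a value in $G_+$ at its left end. Let $\Psi_j$ be the conditional mean of $F$ given the path outside this interval. Telescoping and Cauchy–Schwarz give
$$\operatorname{Var}F\le E\big(F(\phi^{(0)})-F(\phi^{(n-1)})\big)^2\le12ne^{3\eta/\varepsilon}\sum_j\mu_B^{a,y}\Big[1_{G_+}\big(\phi((j-1)\ell)\big)(F-\Psi_j)^2\Big].$$
Apply Step 1 with $L=2\ell$, and let $\eta\to0$. ∎

## 4. The hidden Ising chain

Put $X_j=\phi(jb)$, $\rho=e^{-mb}$ and $v_\pm=1\pm\sqrt\rho\,g$. By Lemma 3(a),
$$v_+v_-\ge(1-o(1))(1-\rho),\qquad mb/3\le v_\pm\le2.\tag{5}$$
Hence the kernels
$$\mathsf M_s(a,y)=\tfrac12\big[v_s(a)v_s(y)+r_b(a,y)\big],\qquad s=\pm1,$$
are positive, and their sum is $p_b$. Given $\phi\sim\mu$, choose independent spins $\sigma_j$, $j\in\mathbb Z$, with probabilities $(\mathsf M_s/p_b)(X_j,X_{j+1})$. Write $\mathbf P$ for the joint law and $\mathbf P^\sigma$ for the law given $\sigma$.

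Since $r_b$ annihilates $v_\pm$ and $1$, we have $\mathsf M_s1=v_s/2$ and $\mathsf M_sv_{s'}=\frac12(1+\rho ss')v_s$. Integrating out the $X_j$ from both ends yields two facts.

**(I1)** $\sigma$ is the Ising chain. Its *walls* $\{\sigma_j\ne\sigma_{j+1}\}$ are independent, with probability $\theta=(1-\rho)/2$.

**(I2)** Under $\mathbf P^\sigma$, $(X_j)$ is a Markov chain with marginals
$$\nu_j=\frac{v_{\sigma_{j-1}}v_{\sigma_j}}{1+\rho\sigma_{j-1}\sigma_j}\,\nu.$$
Its transition density with respect to $\nu_{j+1}$ is $1+r_b/(v_{\sigma_j}\otimes v_{\sigma_j})=1+O(e^{-b/2})$. Given $X$, the field consists of the usual independent bridges.

By (5), either $\nu_j\le4\nu$ or $\nu_j\ge(1-o(1))\nu$. So $\nu_j(G)\to1$ uniformly.

By (I2), maximal correlations under $\mathbf P^\sigma$ decay geometrically. Hence centred functions $Y_i$ of $\phi_{[(i-5)b,(i+5)b]}$ satisfy $\mathbf E^\sigma(\sum Y_i)^2\le C\sum\mathbf E^\sigma Y_i^2$. By duality,
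$$\sum_i\operatorname{Var}^\sigma\big(\mathbf E^\sigma[F\mid\phi_{[(i-5)b,(i+5)b]}]\big)\le C\operatorname{Var}^\sigma F.\tag{6}$$

For a cylinder function $F$, put $f=\mathbf E[F\mid\sigma]$. Let $I_i=[(i-3)b,(i+4)b]$ and $F^{(i)}=\mathbf E[F\mid\sigma,\phi_{I_i}]$. Let $\mathcal O_i$ be the σ-field generated by the spins $\sigma_j$ with $|j-i|\ge4$. Write $\operatorname{Var}_i$ for the variance in $\sigma_i$ given all other spins.

**Lemma 5.** *Each of the quantities*
$$\mathbf E(F-f)^2,\qquad\sum_i\mathbf E\operatorname{Var}_if,\qquad\sum_i\mathbf E\operatorname{Var}(F^{(i)}\mid\mathcal O_i)$$
*is at most $K\mathcal E(F)$.*

*Proof.* For $i<j$, let $D_{ij}=1+o(1)$ be the density of $(X_i,X_j)$ with respect to $\nu_i\otimes\nu_j$, and put
$$\omega_{ij}=\frac{1_G(X_i)}{\nu_i(G)\,D_{ij}(X_i,X_j)}\le2\cdot1_G(X_i).$$
Under $\omega_{ij}\mathbf P^\sigma$, the fields to the left of $ib$ and to the right of $jb$ are independent. The law of the left field depends only on $(\sigma_l)_{l\le i}$. The right field keeps its $\mathbf P^\sigma$-law, which depends only on $(\sigma_l)_{l\ge j-1}$.

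Let $\Psi_{ij}$ be the $\mu$-conditional mean of $F$ given the field outside $(ib,jb)$. For $j-i\le10$, Proposition 4 gives
$$\mathbf E\big[1_G(X_i)(F-\Psi_{ij})^2\big]\le K\mu\big(\|\nabla F\|^2_{[ib,jb]}\big).\tag{7}$$

Let $F_j=\mathbf E^\sigma[F\mid\phi_{[jb,\infty)}]$ and $d_j=F_j-F_{j+1}$. By (I2), the tail is trivial under $\mathbf P^\sigma$, so $\mathbf E(F-f)^2=\sum\|d_j\|^2$, with norms in $L^2(\mathbf P)$.

Take $\omega=\omega_{j-1,j}$ and $\Psi=\Psi_{j-1,j+1}$. The independence above gives $\mathbf E[\omega d_j\Psi]=0$. Given $\sigma$ and $\phi_{[jb,\infty)}$, the variable $\omega$ has mean $1$ and variance $o(1)$. Therefore
$$\|d_j\|^2=\mathbf E[Fd_j]=\mathbf E[(F-\Psi)\omega d_j]-\mathbf E[d_{j-1}d_j(\omega-1)],$$
and so
$$\|d_j\|\le2\|1_G(X_{j-1})(F-\Psi)\|+\tfrac12\|d_{j-1}\|.$$
Taking $\ell^2$ norms in $j$ and using (7) proves the first bound.

Now take $\omega=\omega_{i-4,i+5}$ and $\Psi=\Psi_{i-4,i+5}$. Then $\mathbf E^\sigma[\omega\Psi]$ is $\mathcal O_i$-measurable, and
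$$f-\mathbf E^\sigma[\omega\Psi]=\mathbf E^\sigma[\omega(F-\Psi)]-\operatorname{Cov}^\sigma(F,\omega).$$
By (6), (7) and the first bound, $\sum_i\mathbf E\operatorname{Var}(f\mid\mathcal O_i)\le K\mathcal E(F)$. This implies the second bound. Together with (6) and the law of total variance, it also implies the third. ∎

## 5. The mobility of an isolated kink

Fix a small $\delta>0$. Constants in $O(\delta)$ are absolute. Other constants may depend on $\delta$, and $\varepsilon$ is small given $\delta$.

Choose an even $k\ge0$ in $C_c^\infty$ with $\|k-q'\|_{W^{1,1}}\le\delta$. Write $q_z=q(\cdot-z)$ and $k_z=k(\cdot-z)$, and define
$$\xi_z=\langle\phi,k_z\rangle,\qquad\zeta_z=\frac{E_0}{\sqrt{2\pi\varepsilon}}e^{-\xi_z^2/2\varepsilon},\qquad T_z=\{|\phi-q_z|\le\delta\text{ on }[z-10b,z+10b]\}.$$

On $T_z$, the function $y\mapsto\xi_y$ is $O(\delta)$-close in $C^1([z-9b,z+9b])$ to $(q'*q)(y-z)$. The latter is increasing, with slope $E_0$ at its zero. So $\xi$ has exactly one zero in this interval, within $O(\delta)$ of $z$, and
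$$\int_{z-1}^{z+1}\zeta_y\,dy=1+O(\delta).\tag{8}$$
Call a zero $z$ of $\xi$ a *kink* if $\phi\in T_z$, and an *antikink* if $-\phi\in T_z$.

**Lemma 6.** *There is $\delta'\in(0,\delta)$ such that $\mu(\mathcal R^c)/m$ is negligible, where*
$$\mathcal R=\{\text{for all }|z|\le10b:\ |\xi_z|\le\delta'\text{ implies }\phi\in T_z\text{ or }-\phi\in T_z\}.$$
*Kinks and antikinks each have intensity $(1+o(1))m/4$ under $\mu$.*

*Proof.* Take $\delta_1$ from Lemma 3(d), applied with $\delta/2$. Take $R$ large and $z\in[0,1]$.

Suppose $\phi$ vanishes at some $y\in[-R,R]$. The Modica–Mortola inequality $\frac12\phi'^2+U\ge|\phi'|\sqrt{2U}$ shows that the rate (3) is at least $2S(0)=E_0$, with equality only if $|\phi|=|q_y|$. If $\xi_z=0$, such a $y$ exists, and equality forces $\phi=\pm q_z$.

The rate function has compact level sets. So for some $\delta',c>0$, it is at least $E_0+c$ on the closed set
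$$\Big\{\exists z\in[0,1]:\ |\xi_z|\le\delta',\ \min_\pm\sup_{[-R,R]}|\phi\mp q_z|\ge\delta_1/2\Big\}.$$

The event that $\phi$ is within $\delta_1/2$ of some such $\pm q_z$ on $[-R,R]$ has probability at most $Km$, because $\phi$ then vanishes somewhere. Given this event, $\pm\phi\in T_z$ up to negligible probability, by the Markov property and Lemma 3(d) in both directions. A union bound over $O(b)$ unit intervals proves the first claim.

Let $n_*$ be the intensity of kinks, and let $L\in\{b,2b\}$. On $\mathcal R$, we have $\xi_0<0<\xi_L$ exactly when $(0,L)$ contains a kink, which is then unique. By the Markov property and Lemma 3(a),
$$n_*L+o(m)=\mu(\xi_0<0<\xi_L)=\tfrac14-e^{-m(L-2R)}\mu[g(\phi(R));\xi_0>0]^2+O(e^{-b/2}).$$
The expectation on the right tends to $\frac12$. Subtracting the two cases gives $n_*=(1+o(1))m/4$. ∎

Let $\mathcal I_i$ be the event that, for some $s=\pm1$,
$$\sigma_{i-20}=\dots=\sigma_{i-1}=-s,\qquad\sigma_{i+1}=\dots=\sigma_{i+20}=s.$$
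On this event, flipping $\sigma_i$ moves an isolated wall.

**Proposition 7.** *Uniformly in $F$,*
$$\sum_i\mathbf E[1_{\mathcal I_i}\operatorname{Var}_if]\le(1+o(1))\frac{E_0b^2}{2\varepsilon}\,\mathcal E(F).$$

*Proof.* Let $\mathcal I_i^s\in\mathcal O_i$ be the event that the displayed constraints hold for $4\le|j-i|\le20$. In Steps 1–3, take $i=0$, $s=+1$ and $I=I_0$, and fix the outer spins in $\mathcal I_0^+$.

**Step 1: a reference measure.** Given $\mathcal O_0$, the field $\phi_I$ has the same law as under
$$Q=\frac{v_-(X_{-3})\,v_+(X_4)}{1-\rho^8}\,\mu\le\frac{\mu}{mb}.$$
In particular, $Q(\mathcal R^c)$ is negligible. The tail bound on $\psi_0$ also gives $Q(\phi(x)^8)\le C$.

The function $\bar F=F^{(0)}$ depends on $\phi_I$ and the outer spins only. We write $\nabla\bar F$ for its gradient on $I$ with the boundary pair $\mathbf a=(X_{-3},X_4)$ frozen. This is the conditional mean of $\nabla F|_I$. Subtract a constant so that $Q(\bar F)=0$, and put $V=Q(\bar F^2)$.

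Let $z\in\mathcal Z=[-\frac32b,\frac52b]$. If there is a kink within distance $1$ of $z$, then $dQ/d\mu=(1+o(1))/(2mb)$ by Lemma 3(b). If there is an antikink instead, $m\,dQ/d\mu$ is negligible. If $|\xi_z|>\delta'$, then $\zeta_z$ is negligible. So Lemma 6, (8) and the stationarity of $\mu$ give
$$Q(\zeta_z)=\frac{1+O(\delta)}{8b},\tag{9}$$
and show that $Q(\zeta_z;T_z^c)$ is negligible.

Put $Q_z=\zeta_zQ/Q(\zeta_z)$ and $T_z^I=\{|\phi-q_z|\le\delta\text{ on }I\}\supset T_z$. Define
$$N_z^2=Q_z\big(\|\nabla\bar F\|_I^2\,;\,T_z^I\big).$$
The points $z\in\mathcal Z$ with $\phi\in T_z^I$ lie within $O(\delta)$ of one another, and (8) holds at each of them. Hence
$$\int_{\mathcal Z}N_z^2\,dz\le Cb\,Q(\|\nabla\bar F\|_I^2).\tag{10}$$

**Step 2: a covariance inequality.** The operator $-\partial_x^2+U''(q)$ has spectrum $\{0,\frac32\}\cup[2,\infty)$, and its kernel is spanned by $q'$. Since $E_0<\frac32$, the Hessian of $H+\frac12\xi_z^2$ on the convex set $T_z^I$ satisfies
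$$-\partial_x^2+U''(\phi)+k_z\otimes k_z\ge E_0-O(\delta)\qquad\text{on }H_0^1(I).$$
Apply the Brascamp–Lieb inequality [20] to piecewise linear approximations and pass to the limit. It shows that $Q_z(\cdot\mid\mathbf a,T_z^I)$ satisfies
$$\operatorname{Var}Y\le\frac{\varepsilon}{E_0-O(\delta)}\,E\|\nabla Y\|_I^2.\tag{11}$$

Let $\nu^\pm$ be $\nu$ conditioned on the sign. Call a function $Y$ of $\phi_I$ *admissible* if

* $Q_z(Y^4)\le\varepsilon^{-C}$, and
* the $\mathbf a$-marginal of $YQ_z$ differs from $Q_z(Y)\,\nu^-\otimes\nu^+$ by a negligible amount in total variation.

Any function of $\phi_{[-2b,3b]}$ with this moment bound is admissible. Indeed, given that field, $X_{-3}$ and $X_4$ are independent, and $X_{-3}$ has law proportional to $v_-(a)p_b(a,X_{-2})\nu(da)$. When $X_{-2}\le-\frac12$, as is the case on $T_z^I$, this law is negligibly far from $\nu^-$. The same argument applies to $X_4$.

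Let $s(Y)^2$ be the supremum over $\mathbf a$ of the variance of $Y$ under $Q_z(\cdot\mid\mathbf a,T_z^I)$. We claim that every admissible $Y$ satisfies
$$|\operatorname{Cov}_{Q_z}(\bar F,Y)|\le\Big(\frac{\varepsilon}{E_0-O(\delta)}\Big)^{1/2}s(Y)N_z+e^{-c/\varepsilon}\sqrt V.\tag{12}$$

Let $\bar Y(\mathbf a)$ be the corresponding conditional mean. By (11), $|Q_z[\bar F(Y-\bar Y);T_z^I]|$ is bounded by the first term in (12). The rest of the covariance is $Q_z(\bar F\Upsilon)$, where
$$\Upsilon=(Y-Q_zY)1_{(T_z^I)^c}+(\bar Y-Q_zY)1_{T_z^I}.$$
The $L^1(Q_z)$ norm of $\Upsilon$ is negligible, because $Y$ and $1$ are admissible and $Q_z((T_z^I)^c)$ is negligible. Its $L^4$ norm is at most $\varepsilon^{-C}$, so its $L^2$ norm is negligible as well. Since $Q_z\le\varepsilon^{-C}Q$, (12) follows.

Put $\mathsf f(z)=Q_z(\bar F)$. Then $\mathsf f'(z)=\operatorname{Cov}_{Q_z}(\bar F,Y)$ for the admissible function $Y=-\xi_z\partial_z\xi_z/\varepsilon$. On $T_z^I$ we have $\xi_z=O(\delta)$ and $\partial_z\xi_z=E_0+O(\delta)$, so $\|\nabla Y\|_I\le(E_0^{3/2}+O(\delta))/\varepsilon$. Now (11) and (12) give the sharp estimate
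$$|\mathsf f'(z)|\le(\sqrt{E_0}+O(\delta))N_z+e^{-c/\varepsilon}\sqrt V.\tag{13}$$

**Step 3: one flip.** Let $\sigma,\sigma'$ be the two configurations in $\mathcal I_0$ with the given outer spins, with $\sigma_0=+1$ and $\sigma_0'=-1$. Given $\mathcal O_0$, each has probability $\frac18+o(1)$. So $\mathbf P^\sigma$ and $\mathbf P^{\sigma'}$ are at most $9Q$ as laws of $\phi_I$.

Put $\mathcal Z_0=[-\frac32b,\frac32b]$ and $\mathcal N=\int_{\mathcal Z_0}\zeta_z\,dz$. By (I2), the $\mathbf P^\sigma$-law of $\phi_{[-2b,-b]}$ is at most $Cv_-(X_{-2})\mu$. By Lemma 3(b) and (d), $\xi_{-5b/4}<0$ up to negligible probability. Likewise $\xi_{5b/4}>0$. The event that $\xi$ vanishes between these points while $\mathcal N<\frac12$ depends only on $\phi_I$ and lies in $\mathcal R^c$. Hence $\mathbf P^\sigma(\mathcal N<\frac12)$ is negligible.

Define
$$Y=\frac{d\mathbf P^\sigma}{dQ}\cdot\frac1{\mathcal N\vee\frac12}\le18,\qquad\varrho(z)=1_{\mathcal Z_0}(z)\,\mathbf E^\sigma\Big[\frac{\zeta_z}{\mathcal N\vee\frac12}\Big].$$
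This $Y$ is admissible. Indeed, $YQ_z$ is $\mathbf P^\sigma$ multiplied by a function of $\phi_{[-2b,3b]}$. Given that field, the $\mathbf P^\sigma$-law of $\mathbf a$ is negligibly far from $\nu^-\otimes\nu^+$, by (I2). Therefore (9), (10) and (12) give
$$f(\sigma)=\int_{\mathcal Z_0}Q(\zeta_z)Q_z(\bar FY)\,dz+O(e^{-c/\varepsilon}\sqrt V)=\int\varrho\,\mathsf f\,dz+O(\sqrt{\mathrm{Err}}),$$
where $\mathrm{Err}=Q(\|\nabla\bar F\|_I^2)+e^{-c/\varepsilon}V$.

By (I2), $\varrho$ depends only on $\sigma_{-3},\dots,\sigma_2$, and these spins equal $\sigma'_{-2},\dots,\sigma'_3$. So the same argument on $\mathcal Z_0+b$ gives the same formula for $f(\sigma')$, with $\varrho(\cdot-b)$ in place of $\varrho$.

Let $\iota(z)=\int_{z-b}^z\varrho$. This function is nonnegative and supported in $\mathcal Z$. Since $\int\varrho\le1$,
$$\int\iota\le b,\qquad\sum_i\iota(z-ib)\le1.\tag{14}$$
Integration by parts gives $f(\sigma')-f(\sigma)=\int\iota\,\mathsf f'+O(\sqrt{\mathrm{Err}})$. Also
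$$\mathbf E[1_{\mathcal I_0}\operatorname{Var}_0f\mid\mathcal O_0]=(\tfrac1{16}+o(1))(f(\sigma')-f(\sigma))^2.$$
By (13), Cauchy–Schwarz and (9),
$$\mathbf E[1_{\mathcal I_0}\operatorname{Var}_0f\mid\mathcal O_0]\le(1+O(\delta))\frac{E_0b^2}2\int\iota(z)\,Q\big(\zeta_z\|\nabla\bar F\|_I^2;T_z^I\big)dz+C\,\mathrm{Err}.$$

**Step 4: summation.** Sum over $i$ and $s$, and use Jensen's inequality to replace $\nabla\bar F$ by $\nabla F$. By Lemma 5, the error terms add up to at most $C(\varepsilon^{-1}+Ke^{-c/\varepsilon})\mathcal E(F)=o(b^2/\varepsilon)\mathcal E(F)$.

In the main term, $|\nabla F(x)|^2$ carries the weight
$$\sum_{i:\,x\in I_i}\ \sum_s1_{\mathcal I_i^s}\int\iota(z-ib)\,\zeta_z\,1\{s\phi\in T_z^{I_i}\}\,dz.$$
Suppose that $(i,s,z)$ and $(i',s',z')$ both contribute. Then $|i-i'|\le7$, so $s=s'$. The field $s\phi$ is negative at the left end of $I_i\cap I_{i'}$ and positive at its right end. It therefore has a zero there, which is within $O(\delta)$ of both $z$ and $z'$.

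So all contributing $z$ lie within $O(\delta)$ of one another. By (8) and (14), the weight is at most $1+O(\delta)$. Since $\delta$ is arbitrary, the proposition follows. ∎

## 6. Decimation and the lower bound on the gap

Let $w=\lceil e^{E_0/4\varepsilon}\rceil$ and $W=wb$, so that $mW\to0$. The spins $\tau_i=\sigma_{iw}$ again form an Ising chain. Put $\tilde f=\mathbf E[F\mid\tau]$.

For the chain $\sigma$, let $\beta=1/\cosh(mb)$ and
$$\Delta_j=\sigma_j-\tfrac\beta2(\sigma_{j-1}+\sigma_{j+1}).$$
This is $\sigma_j$ minus its conditional mean given the other spins. Its conditional variance $c_j$ is $1$ if $\sigma_{j-1}\ne\sigma_{j+1}$, and $\tanh^2(mb)$ otherwise. With $\partial_jf=\frac12(f|_{\sigma_j=1}-f|_{\sigma_j=-1})$,
$$\mathbf E[f\Delta_j\mid\sigma_l,\,l\ne j]=c_j\partial_jf,\qquad\operatorname{Var}_jf=c_j(\partial_jf)^2.\tag{15}$$
Tildes denote the same objects for $\tau$; in particular $\tilde\beta=1/\cosh(mW)$.

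We use two classical facts about heat-bath dynamics of the Ising chain, which follow from monotone coupling and Glauber's linear equation for the mean [21]. The gap on $\mathbb Z$ is $1-\beta$. On $w-1$ sites with frozen ends, the gap is at least $1-\cos(\pi/w)$. Thus the form
$$\mathcal D(\tilde f)=(1-\tilde\beta)^{-1}\sum_i\mathbf E\big[\tilde c_i(\tilde\partial_i\tilde f)^2\big]$$
satisfies $\operatorname{Var}\tilde f\le\mathcal D(\tilde f)$. Write $\bar{\mathcal E}=\mathcal E/\lambda$.

**Proposition 8.** *Uniformly in $F$,*
$$\mathbf E(F-\tilde f)^2\le o(1)\,\bar{\mathcal E}(F),\qquad\mathcal D(\tilde f)\le(1+o(1))\,\bar{\mathcal E}(F).$$

*Proof.* Given $\tau$, the segments of $\sigma$ are independent. Lemma 5 and the gap on a segment give $\mathbf E(F-\tilde f)^2\le Kw^2\mathcal E(F)$. Since $Kw^2\lambda\to0$, the first bound follows.

Let $\kappa_j=1$ on $\mathcal I_j$ and $\kappa_j=w^{-1/2}$ otherwise. Proposition 7 and Lemma 5 give
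$$\sum_j\mathbf E[\kappa_j\operatorname{Var}_jf]\le(1+o(1))\frac{E_0b^2}{2\varepsilon}\mathcal E(F).\tag{16}$$

Put $\Lambda_j=\sinh(mb(w-|j|)_+)/\sinh(mW)$, so that $\Lambda_j\le(1-|j|/w)_+$. Summation by parts gives the exact identity
$$\sum_j\Lambda_j\Delta_j=\alpha\tilde\Delta_0,\qquad\alpha=\frac{\tanh(mb)}{\tanh(mW)}=\frac{1+o(1)}w.$$
Let $\mathbf E'$ denote conditioning on $(\tau_i)_{i\ne0}$. By (15), $\alpha\tilde c_0\tilde\partial_0\tilde f=\sum_j\Lambda_j\mathbf E'[c_j\partial_jf]$. Cauchy–Schwarz gives
$$\alpha^2\tilde c_0^2(\tilde\partial_0\tilde f)^2\le\Big(\sum_j\Lambda_j\mathbf E'[\kappa_j\operatorname{Var}_jf]\Big)\Big(\sum_j\Lambda_j\mathbf E'[c_j/\kappa_j]\Big).\tag{17}$$

Under $\mathbf E'$, the $2w$ wall variables between $-w$ and $w$ are conditioned only on the parity of their sum, and $w\theta\to0$.

* For odd parity, $\tilde c_0=1$, and $\sigma_{j-1}\ne\sigma_{j+1}$ has probability $(1+o(1))/w$.
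* For even parity, $\tilde c_0=(4+o(1))w^2\theta^2$, and that event has probability $(4+o(1))w\theta^2$.

In both cases, $\mathbf E'c_j=(1+o(1))\tilde c_0/w$ for $|j|<w$.

Off $\mathcal I_j$, either $c_j\le C\theta^2$, or there are two walls within distance $20$ of $j$. So for $|j|\le w-20$,
$$\mathbf E'[c_j1_{\mathcal I_j^c}]\le C\theta^2\le C\tilde c_0/w^2.$$
For the boundedly many remaining $j$, we have $\Lambda_j\le20/w$. Hence the last factor in (17) is at most $(1+o(1)+Cw^{-1/2})\tilde c_0$.

Divide (17) by $\alpha^2\tilde c_0$, take expectations, and sum over translates using $\sum_i\Lambda_{j-iw}\le1$. With (16), this gives
$$\sum_i\mathbf E[\tilde c_i(\tilde\partial_i\tilde f)^2]\le(1+o(1))\frac{E_0W^2}{2\varepsilon}\mathcal E(F).$$
Since $1-\tilde\beta=(1+o(1))m^2W^2/2$, the second bound follows. ∎

Consequently,
$$\operatorname{Var}_\mu F=\mathbf E(F-\tilde f)^2+\operatorname{Var}\tilde f\le(1+o(1))\,\bar{\mathcal E}(F).\tag{18}$$
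This is the lower bound in Theorem 1. Both (18) and Proposition 8 extend to the domain of $\mathcal E$ by closure.

## 7. The upper bound and the scaling limit

Fix $\delta,k,\delta'$ as in §5. Let $\chi$ be smooth, odd and nondecreasing, and equal to $\operatorname{sgn}$ outside $[-\delta',\delta']$. For $h\in C_c^\infty$, put
$$F_h=\int h(x)\,\chi(\xi_{x/m})\,dx.$$
This function is centred and bounded by $\|h\|_1$. It lies in the domain of $\mathcal E$, as a limit of Riemann sums.

By Lemma 3, the variables $\chi(\xi_z)$, $g(\phi(z))$, $\phi(z)$ and $\operatorname{sgn}\phi(z)$ differ by $o(1)$ in $L^2(\mu)$. Moreover,
$$\mu[g(\phi(z))g(\phi(z'))]=e^{-m|z-z'|},\qquad\mathbf E[\sigma_jg(X_j)]=\sqrt\rho.\tag{19}$$
It follows that
$$\mu(F_hF_{\tilde h})\to\iint h(x)\tilde h(y)e^{-|x-y|}dx\,dy,\qquad\|F_h-M_h\|_{L^2(\mathbf P)}\to0,\tag{20}$$
where $M_h=mW\sum_ih(imW)\tau_i$.

**Lemma 9.** *For small $\varepsilon$,*
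$$\bar{\mathcal E}(F_h)\le(2+O(\delta))\|h\|_2^2,\tag{21}$$
*and for all $Y$ in the domain of $\mathcal E$,*
$$\big|\bar{\mathcal E}(F_h,Y)-\mu(F_{h-h''}Y)\big|\le O(\sqrt\delta)\,\|h\|_2\,\bar{\mathcal E}(Y)^{1/2}.\tag{22}$$

*Proof.* We have $\nabla F_h=m\int h(mz)\chi'(\xi_z)k_z\,dz$. Let $k$ be supported in $[-R,R]$. Expand the square, use $2|h(x)h(y)|\le h(x)^2+h(y)^2$, and apply stationarity:
$$\mathcal E(F_h)\le\varepsilon m\|h\|_2^2\,\|k\|_2^2\;\mu\Big[\chi'(\xi_0)\int_{-2R}^{2R}\chi'(\xi_z)\,dz\Big].$$
The event $\mathcal R^c$ contributes $o(m)$ to this expectation. On $\mathcal R$, the function $\chi'(\xi_z)$ vanishes except near a kink or antikink, and its integral near each one is $2/E_0+O(\delta)$. By Lemma 6, the expectation is $\frac m2(4/E_0^2+O(\delta))$. Since $\|k\|_2^2=E_0+O(\delta)$, (21) follows.

By (15), $\mathcal D(M_h,\tilde f)=\mathbf E[M'\tilde f]$, where
$$M'=(1-\tilde\beta)^{-1}mW\sum_ih(imW)\tilde\Delta_i.$$
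Summation by parts and Taylor's formula give $M'-M_{h-h''}\to0$ uniformly. Since $(1-\partial_x^2)e^{-|x|}$ is twice the Dirac mass, (20) shows that both $\mathcal D(M_h)$ and $\mu(F_hF_{h-h''})$ tend to $2\|h\|_2^2$.

For centred $Y$, (18), (20) and Proposition 8 now give
$$\mu(F_{h-h''}Y)=\mathcal D(M_h,\mathbf E[Y\mid\tau])+o(1)\|Y\|_{L^2(\mu)}\le(\sqrt2\|h\|_2+o(1))\,\bar{\mathcal E}(Y)^{1/2}.$$
By the Riesz theorem, there is $F^*$ with $\bar{\mathcal E}(F^*,Y)=\mu(F_{h-h''}Y)$ for all $Y$, and $\bar{\mathcal E}(F^*)\le2\|h\|_2^2+o(1)$. Therefore
$$\bar{\mathcal E}(F^*-F_h)=\bar{\mathcal E}(F^*)-2\mu(F_{h-h''}F_h)+\bar{\mathcal E}(F_h)\le O(\delta)\|h\|_2^2.$$
This proves (22). ∎

**Proof of Theorem 1.** The lower bound is (18). For the upper bound, test with $F_h$. By (20) and (21), the upper limit of the gap divided by $\lambda$ is at most
$$\frac{(2+O(\delta))\|h\|_2^2}{\iint h(x)h(y)e^{-|x-y|}dx\,dy}.$$
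Let $\delta\to0$. Then replace $h$ by $h(\cdot/L)$ and let $L\to\infty$. The ratio tends to $1$. ∎

**Proof of Theorem 2.** At all times the law of $u$ is at most $C\mu$, so we may replace $u$ by its sign. It then suffices to prove that the moments converge to (2).

Let $P_t$ be the semigroup of $\bar{\mathcal E}$. Consider a moment with $n$ factors at the latest rescaled time $s+t$, and all other factors at times at most $s$. By the Markov property and reversibility, it equals
$$c_n^\varepsilon(t,\mathbf x)=\mu\Big[(P_tA)\prod_{i=1}^n\operatorname{sgn}\phi(x_i/m)\Big],$$
where $|A|\le C$ and $A$ does not depend on $n$, $t$ or $\mathbf x$. The spectral theorem gives $\bar{\mathcal E}(P_tA)\le C/t$.

*Compactness.* By (19), $|c_n^\varepsilon(t,\mathbf x)-c_n^\varepsilon(t,\mathbf y)|\le C|\mathbf x-\mathbf y|+o(1)$. For test functions $h_1,\dots,h_n$, put $\Pi=\prod_iF_{h_i}$. Then
$$\int c_n^\varepsilon(t,\mathbf x)\prod_ih_i(x_i)\,d\mathbf x=\mu[(P_tA)\Pi]+o(1).$$
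By (21), $\bar{\mathcal E}(\Pi)\le C$, so $\mu[(P_tA)\Pi]$ is uniformly $\frac12$-Hölder in $t$. Along subsequences, all the $c_n^\varepsilon$ therefore converge locally uniformly to bounded continuous functions $c_n$ on $[0,\infty)\times\mathbb R^n$.

*The limit equation.* Suppose the $h_i$ have disjoint supports. For small $\varepsilon$, so do the gradients $\nabla F_{h_i}$. With $\Pi_i=\prod_{j\ne i}F_{h_j}$, the product rule and (22) give
$$\frac d{dt}\mu[(P_tA)\Pi]=-\sum_i\bar{\mathcal E}\big((P_tA)\Pi_i,F_{h_i}\big)=\sum_i\mu\big[(P_tA)\Pi_iF_{h_i''-h_i}\big]+O\big(\sqrt\delta\,(1+t^{-1/2})\big).$$
The last constant does not depend on $\delta$ or $\varepsilon$. Integrate in $t$, let $\varepsilon\to0$, and then let $\delta\to0$. We obtain
$$\partial_tc_n=\sum_{i=1}^n(\partial_{x_i}^2-1)c_n$$
off the diagonals, in the sense of distributions and hence classically.

*Identification.* On a diagonal $x_i=x_j$, the function $c_n$ equals $c_{n-2}$ of the remaining variables, because signs square to $1$. Apply Itô's formula up to the first collision of $n$ Brownian motions, and induct on $n$. This expresses $c_n(t,\cdot)$ through the functions $c_l(0,\cdot)$ by exactly the annihilating Brownian motions and the exponential weight in (2).

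The functions $c_l(0,\cdot)$ are limits of moments involving only times at most $s$. Induction on the number of distinct positive times, starting from the hypothesis at time $0$, identifies every limit point with (2).

Finally, for the stationary solution, the description of $\Sigma_0$ follows from (I1) and (19), since $\theta/(mb)\to\frac12$. ∎

## References

1. N. Berglund, B. Fernandez, B. Gentz, *Metastability in interacting nonlinear stochastic differential equations II: Large-N behaviour*, Nonlinearity 20 (2007).
2. W. Faris, G. Jona-Lasinio, *Large fluctuations for a nonlinear heat equation with noise*, J. Phys. A 15 (1982).
3. N. Berglund, B. Gentz, *Sharp estimates for metastable lifetimes in parabolic SPDEs: Kramers' law and beyond*, Electron. J. Probab. 18 (2013).
4. F. Barret, *Sharp asymptotics of metastable transition times for one dimensional SPDEs*, Ann. IHP Probab. Stat. 51 (2015).
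5. M. Brooks, G. Di Gesù, *Sharp tunneling estimates for a double-well model in infinite dimension*, arXiv:1911.03187; *Eyring–Kramers asymptotics for infinite-dimensional stochastic gradient systems*, arXiv:2606.16083.
6. T. Funaki, *The scaling limit for a stochastic PDE and the separation of phases*, Probab. Theory Relat. Fields 102 (1995).
7. S. Brassesco, A. De Masi, E. Presutti, *Brownian fluctuations of the interface in the D=1 Ginzburg–Landau equation with noise*, Ann. IHP Probab. Stat. 31 (1995).
8. W. Xu, W. Zhao, S. Zhou, *Interface fluctuations for 1D stochastic Allen–Cahn equation revisited*, arXiv:2402.19070.
9. S. Weber, *The sharp interface limit of the stochastic Allen–Cahn equation*, PhD thesis, Warwick (2014).
10. H. Weber, *Sharp interface limit for invariant measures of a stochastic Allen–Cahn equation*, Comm. Pure Appl. Math. 63 (2010).
11. F. Otto, H. Weber, M. Westdickenberg, *Invariant measure of the stochastic Allen–Cahn equation: the regime of small noise and large system size*, Electron. J. Probab. 19 (2014).
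12. L. Bertini, P. Buttà, G. Di Gesù, *Asymptotics of the $\phi^4_1$ measure in the sharp interface limit*, arXiv:2407.02225.
13. S. Habib, G. Lythe, *Dynamics of kinks: nucleation, diffusion and annihilation*, Phys. Rev. Lett. 84 (2000).
14. I. Fatkullin, E. Vanden-Eijnden, *Coarsening by diffusion-annihilation in a bistable system driven by noise*, preprint (2003).
15. L. R. G. Fontes, M. Isopi, C. M. Newman, K. Ravishankar, *Coarsening, nucleation, and the marked Brownian web*, Ann. IHP Probab. Stat. 42 (2006).
16. K. Iwata, *An infinite dimensional stochastic differential equation with state space $C(\mathbb R)$*, Probab. Theory Relat. Fields 74 (1987).
17. H. Kawabi, M. Röckner, *Essential self-adjointness of Dirichlet operators on a path space with Gibbs measures via an SPDE approach*, J. Funct. Anal. 242 (2007).
18. E. Harrell, *Double wells*, Comm. Math. Phys. 75 (1980); B. Simon, *Semiclassical analysis of low lying eigenvalues I, II*, Ann. IHP A 38 (1983) and Ann. of Math. 120 (1984).
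19. T. Funaki, *Random motion of strings and related stochastic evolution equations*, Nagoya Math. J. 89 (1983).
20. H. Brascamp, E. Lieb, *On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems*, J. Funct. Anal. 22 (1976).
21. R. Glauber, *Time-dependent statistics of the Ising model*, J. Math. Phys. 4 (1963).
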